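\documentclass[12pt]{article}
\usepackage{a4wide, amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\length}{length}
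\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{{\large Subvarieties of very general hypersurfaces in positive characteristic}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

This paper carries over to positive characteristic the theorems of Ein, Voisin and Pacienza on subvarieties of very general hypersurfaces. In its simplest form the result reads as follows.

\begin{Theorem}\label{main}
Let $X\subset \PP^n$ be a very general hypersurface of degree $d$ over an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item If $d\ge \frac{3n+2}{2}$ then every positive-dimensional subvariety of $X$ either is of general type or is contained in the union of the lines of $X$.
\item If $n\ge 6$ and $d\ge 2n-2$ then every positive-dimensional subvariety of $X$ is of general type.
\end{enumerate}
\end{Theorem}

There is no restriction on $p$, and the bound in (2) is optimal. Finer statements, which take the dimension of the subvariety into account, appear later. These are Ein's bound for complete intersections (Theorem \ref{ein}), a sharper form of (1) (Theorem \ref{lines}) and Voisin's bound for hypersurfaces (Corollary \ref{voisin}).

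Over the complex numbers, part (2) is due to Pacienza \cite{Pa}, following Clemens \cite{Cl}, Ein \cite{Ei} and Voisin \cite{Vo}. For results of type (1) see \cite{ClR}, \cite{Pa}, \cite{CoR} and \cite{BP}. The proofs restrict differential forms to a family of subvarieties whose base is \'etale over the space of hypersurfaces. In characteristic $p$ the base can be inseparable, and the forms can be lost. Indeed, smooth hypersurfaces of arbitrarily large degree can be unirational \cite{Sh}.

Riedl and Woolf \cite{RW} showed in characteristic $p$ that a very general hypersurface of degree $d\ge 2n-1$ contains no rational curves, and they pointed out that no proof of Voisin's theorem was known. Smith \cite{Sm} bounded the covering gonality of very general hypersurfaces from below. Their arguments use zero-cycles, and they do not exclude, for instance, abelian surfaces of large covering gonality.

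We replace differential forms by linear functionals on top degree compactly supported cohomology with coefficients in $\ZZ/p^s$. Inseparable and wildly ramified covers destroy only a bounded part of these as $s$ grows. The principal new step is a count of their iterated residues, which bounds from below the geometric genus of the members of any covering family (Theorem \ref{cover}). The use of Frobenius-stable top cohomology as an obstruction to uniruledness is older (see \cite{Es} and \cite{Pt}).

The passage from arbitrary subvarieties to covering families is the technique of Riedl and Yang \cite{RY}, with its refinement by Coskun and Riedl \cite{CoR}. We prove the versions that we need. As in \cite{Vo}, \cite{ClR} and \cite{Pa}, one is left with subvarieties swept out by lines of high contact. We treat these by an explicit degeneration of the variety of such lines.

\medskip

Section 1 sets up residues. Section 2 contains the bound for covering families. It is applied to complete intersections in Section 3 and to hypersurfaces in Section 4, where Theorem \ref{main} is proved.

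\subsection{Notation and conventions}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $k_0=\overline{\FF}_p$. Varieties are integral. A complete intersection is \emph{very general} if the coefficients of its equations are algebraically independent over $\FF_p$. This condition removes countably many proper closed subsets of the parameter space.

We do not use resolution of singularities. For a variety $Y$, consider all normal projective varieties $Y'$ with a dominant generically finite rational map to $Y$, separable or not. We write $p_g(Y)\ge g$ if $h^0(Y',K_{Y'})\ge g$ for every such $Y'$. We say that $Y$ is \emph{of general type} if every $K_{Y'}$ is big. These conditions imply the usual ones for any smooth model of $Y$.

We put $\Lambda=\ZZ/p^s$ for a positive integer $s$, and we write $H^i_c(U)$ for the \'etale cohomology $H^i_c(U,\Lambda)$. The Witt vectors of $k$ are denoted by $W$, and $W_s=W/p^s$.

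\section{Preliminaries}

We use the base change and finiteness theorems for $R\pi_!$ and the invariance of \'etale cohomology under universal homeomorphisms \cite[VIII, XIV, XVII]{SGA}. We also use that $H^i_c(U,\mathcal F)=0$ for $i>\dim U$ and every sheaf $\mathcal F$ of $\Lambda$-modules \cite[X, 5.2]{SGA}.

So on a variety $B$ of dimension $b$ the functor $H^b_c(B,-)$ is right exact, and it kills sheaves supported in smaller dimension. If the fibres of $\pi:U\to B$ have dimension at most $\kappa$, then
\begin{equation}\label{leray}
H^{b+\kappa}_c(U)=H^b_c(B,R^\kappa\pi_!\Lambda).
\end{equation}
The Artin--Schreier sequence gives $H^i(\PP^r,\Lambda)=0$ for $i>0$, and hence $H^*_c(\A^1)=0$. For a normal projective variety $Y$ of dimension $\kappa$ it gives
\begin{equation}\label{AS}
\length H^\kappa(Y,\Lambda)\le s\cdot h^\kappa(Y,\O_Y)=s\cdot h^0(Y,K_Y).
\end{equation}

\medskip

For an $n$-dimensional $k$-variety $U$ put $M(U)=\mathrm{Hom}(H^n_c(U),\Lambda)$. If $U'\subset U$ is dense and open then $M(U)\subset M(U')$. The elements of the union of these groups are called \emph{classes} of the function field $L=k(U)$.

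Let $w$ be a divisorial valuation of $L/k$ and let $\alpha$ be a class. Choose a normal model $\bar U$ with a prime divisor $D$ inducing $w$, such that $\alpha\in M(U)$ for $U=\bar U\setminus D$. Composing $\alpha$ with the boundary map $H^{n-1}_c(D)\to H^n_c(U)$ gives a class $\res_w\alpha$ of $k(w)$. It is independent of the choices.

A finite flat map $f:U'\to U$ has a trace $f_*\Lambda\to\Lambda$ \cite[XVII, 6.2.3]{SGA}. On stalks this is the sum over the points of the fibre, weighted by their lengths. So for any finite extension $L'/L$, composition with the trace takes a class $\alpha$ of $L$ to a class $\alpha_{L'}$ of $L'$. The kernel of $\alpha\mapsto\alpha_{L'}$ is killed by $[L':L]$.

\begin{Lemma}\label{res}
\begin{enumerate}
\item Let $Y$ be normal. A class lies in $M(Y)$ if and only if its residues along all prime divisors of $Y$ vanish.
\item If $Y$ is smooth, $\alpha\in M(Y)$ and $w$ has a centre on $Y$, then $\res_w\alpha=0$.
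\item If $w'$ is a valuation of $L'$ above $w$, with ramification index $e(w')$, then
$$\res_{w'}(\alpha_{L'})=e(w')\,(\res_w\alpha)_{k(w')}.$$
\end{enumerate}
\end{Lemma}

\begin{proof}
For a dense open $U\subset Y$ the sequence
$$H^{n-1}_c(Y\setminus U)\to H^n_c(U)\to H^n_c(Y)\to 0$$
is exact. Its first term is generated by the groups $H^{n-1}_c$ of arbitrarily small dense open subsets of the divisorial components of $Y\setminus U$. This proves (1).

For (2), blow up the centre of $w$ repeatedly, each time first shrinking the variety so that the centre is smooth. After finitely many steps the centre is a divisor \cite[Lemma 2.45]{KM}. The fibres of these blow-ups are projective spaces, so the blow-ups do not change $H^*_c$. Now apply (1).

For (3), let $f:\bar U'\to\bar U$ be the normalization in $L'$. After shrinking $\bar U$ around the generic point of $D$, the map $f$ is flat and $f^*D=\sum e_jD'_j$, with the $D'_j$ disjoint and flat over $D$. Over $D$ the trace of $f$ is the sum of $e_j$ times the traces of $D'_j\to D$. Being a map of sheaves, the trace commutes with boundary maps.
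\end{proof}

An \emph{arrangement variety of level} $m\ge 0$ is a product $U=\prod U_i$, where $U_i$ is the complement in $\PP^{n_i}$ of $n_i+1+m_i$ hyperplanes in general position and $m_i\ge m$. Factors with $n_i=0$ are allowed; they are points. Let $H$ be one of the hyperplanes in a factor of positive dimension. We write $U^+$ for the variety obtained by not removing $H$, and we put $U^H=U^+\setminus U$. Then $U^H$ has level $m$. If $m\ge1$ then $U^+$ has level $m-1$.

\begin{Lemma}\label{arr}
Let $U$ be an arrangement variety of dimension $n$. Then $H^i_c(U)=0$ for $i\ne n$, and $H^n_c(U)$ is a non-zero free $\Lambda$-module. The residue along $U^H$ gives an exact sequence
$$0\to M(U^+)\to M(U)\to M(U^H)\to 0.$$
\end{Lemma}

\begin{proof}
Use induction on $\sum(n_i+m_i)$ and the long exact sequence of $U^+=U\sqcup U^H$. If the factor containing $H$ has $m_i=0$, then $U^+$ is a product with $\A^1$, so $H^*_c(U^+)=0$.
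\end{proof}

\section{Geometric genus in covering families}

Let $\X\to S$ be a dominant morphism of $k_0$-varieties, and let $Y$ be a variety over an algebraically closed field $\Omega\supset k_0$. We say that $Y$ \emph{sweeps out} $\X$ if there is a rational map from $Y$ to the fibre of $\X$ over some point of $S(\Omega)$ with two properties. It is generically finite onto its image, and it sends the generic point of $Y$ to the generic point of $\X$. This property passes to generically finite covers of $Y$.

A \emph{degeneration of level $m$} of $\X/S$ consists of an open neighbourhood $T$ of $0$ in $\A^1_k=\Spec k[t]$, for some $k$, and a smooth morphism of varieties $V\to T$, subject to the following conditions. Here $T^\circ=T\setminus 0$ and $V^\circ=V\times_TT^\circ$.
\begin{enumerate}
\item[(a)] $V^\circ$ is proper over $T^\circ$. It is a connected component of $\X\times_ST^\circ$ for a morphism $T^\circ\to S$ taking the generic point to the generic point.
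\item[(b)] The fibre $U$ over $0$ is an arrangement variety of level $m$.
\item[(c)] For every $s$ the residue map $M(V^\circ)\to M(U)$ is surjective.
\end{enumerate}

\begin{Theorem}\label{cover}
Suppose that $\X/S$ has a degeneration of level $m\ge 0$. Let $Y$ be a variety of dimension $\kappa\ge1$ that sweeps out $\X$. Then
$$p_g(Y)\ge\binom{m+\kappa}{\kappa}.$$
If $m\ge 1$ then $Y$ is of general type.
\end{Theorem}

\begin{proof}
It suffices to bound $h^0(K_Y)$, and to prove that $K_Y$ is big when $m\ge 1$, for normal projective $Y$. We divide the argument into five steps.

\medskip
\emph{Step 1.} We begin by measuring how much cohomology of the fibres of a fibration is needed to carry a given group of classes.

Let $k\subset K\subset L$ be finitely generated fields, with $\trdeg K/k=b$ and $\trdeg L/K=\kappa$. Let $M$ be a finite group of classes of $L$. Consider a model $\pi:U\to B$ of $L/K$ with fibres of dimension at most $\kappa$ and with $M\subset M(U)$. Consider also a map from $R^\kappa\pi_!\Lambda$ to a constructible sheaf $\cQ$ such that, under (\ref{leray}), every element of $M$ factors through $H^b_c(B,\cQ)$.

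We define $\rho_K(M)$ to be the least possible length of the geometric generic stalk of $\cQ$, over all such data. Given such data, we may shrink $U$ and $B$, and we may replace $\cQ$ by the image of $R^\kappa\pi_!\Lambda$.

\begin{Lemma}\label{size}
Let $w$ be a divisorial valuation of $L/k$.
\begin{enumerate}
\item If $M$ has an element of order $p^a$ then $\rho_K(M)\ge a$.
\item If $v=w|_K$ is non-trivial then $\trdeg k(w)/k(v)=\kappa$ and
$$\rho_K(M)\ge\rho_{k(v)}(\res_wM).$$
\item If $w$ is trivial on $K$ and $M_0\subset M$ is killed by $\res_w$, then
$$\rho_K(M)\ge\rho_K(\res_wM)+\rho_K(M_0).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose data computing $\rho_K(M)$. If $\rho_K(M)<a$ then $p^{a-1}\cQ$ is supported in dimension less than $b$. So $p^{a-1}$ kills $H^b_c(B,\cQ)$, which proves (1).

In case (2) we have $\trdeg k(w)/k(v)\le\kappa$ and $\trdeg k(v)/k\le b-1$. The two degrees add up to $b+\kappa-1$, so both inequalities are equalities and $v$ is divisorial. After shrinking, $\pi$ extends to a morphism of normal varieties
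$$\bar\pi:U\sqcup D\to B\sqcup E$$
with fibres of dimension at most $\kappa$. Here $D$ and $E$ are the divisors of $w$ and $v$, and $D=\bar\pi^{-1}(E)$ as a set.

Put $\cR=R^\kappa\bar\pi_!\Lambda$ and let $j$ be the inclusion of $B$. Let $\bar\cQ$ be the image of $\cR\to j_*\cQ$. The stalk of $j_*\cQ$ at a geometric generic point of $E$ consists of the inertia invariants in the generic stalk of $\cQ$. So the stalk of $\bar\cQ$ at that point has length at most $\rho_K(M)$. In the commutative square
$$\begin{array}{ccc}
H^{b-1}_c(E,\cR|_E)&\longrightarrow&H^b_c(B,\cR|_B)\\
\downarrow&&\downarrow\\
H^{b-1}_c(E,\bar\cQ|_E)&\longrightarrow&H^b_c(B,\cQ)
\end{array}$$
the upper row is, up to sign, the boundary map defining $\res_w$. Hence $\res_wM$ factors through the lower left group, which proves (2).

In case (3), after shrinking, $\pi$ extends to $U\sqcup D\to B$, and the fibres of $\pi_D:D\to B$ have dimension at most $\kappa-1$. We may assume that $R^\kappa\pi_!\Lambda\to\cQ$ is onto. The boundary map defining $\res_w$ is, up to sign, obtained by applying $H^b_c(B,-)$ to $R^{\kappa-1}(\pi_D)_!\Lambda\to R^\kappa\pi_!\Lambda$.

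Let $\cQ'\subset\cQ$ be the image of $R^{\kappa-1}(\pi_D)_!\Lambda$. Then $\res_wM$ factors through $H^b_c(B,\cQ')$. By right exactness, $M_0$ factors through $H^b_c(B,\cQ/\cQ')$. The generic lengths of $\cQ'$ and $\cQ/\cQ'$ add up to that of $\cQ$.
\end{proof}

\medskip
\emph{Step 2.} Next we estimate $\rho$ for the classes of an arrangement variety, after an arbitrary finite extension.

\begin{Lemma}\label{estimate}
Let $U$ be an arrangement variety of level $m$, let $L/k(U)$ be a finite extension and let $a$ be a positive integer. Let $k\subset K\subset L$ be a subfield with $\trdeg L/K=\kappa$. Then there is a constant $C$ such that for all $s$
$$\rho_K\bigl(aM(U)_L\bigr)\ge\binom{m+\kappa}{\kappa}s-C.$$
\end{Lemma}

\begin{proof}
By Lemma \ref{arr}, $M(U)$ has an element of order $p^s$. The kernel of $M(U)\to aM(U)_L$ is killed by $a[L:k(U)]$. So Lemma \ref{size}(1) settles the cases $\kappa=0$ and $m=0$.

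In the remaining cases we use induction on $\dim U+m$. Choose a hyperplane $H$ as in Lemma \ref{arr}, and a valuation $w$ of $L$ above the divisor $U^H$. By Lemmas \ref{arr} and \ref{res}(3),
$$\res_w\bigl(aM(U)_L\bigr)=a\,e(w)\,M(U^H)_{k(w)},\qquad \res_w\bigl(aM(U^+)_L\bigr)=0.$$
If $w$ is non-trivial on $K$, apply Lemma \ref{size}(2) and the induction hypothesis for $U^H$. If $w$ is trivial on $K$, apply Lemma \ref{size}(3), the induction hypothesis for $U^H$ and $U^+$, and the identity
$$\binom{m+\kappa-1}{\kappa-1}+\binom{m-1+\kappa}{\kappa}=\binom{m+\kappa}{\kappa}.\qedhere$$
\end{proof}

\medskip
\emph{Step 3.} Here we turn $Y$ into a fibration on a finite extension of $k(V)$.

Let $k_1$ be the algebraic closure of $k_0(S)$ in $\Omega$. Let $X_1$ be the irreducible component of $\X\times_S\Spec k_1$ dominated by $Y$. Spread $Y$ out to a flat projective family $\pi:\cG\to B$ over an affine $k_1$-variety. We may assume that the geometric fibres are normal and integral, and that they have the same $h^\kappa(\O)$ as $Y$. A dense open subset $\cG^\circ$ has a dominant morphism $\psi$ to $X_1$ that is quasi-finite on the fibres of $\pi$.

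Suppose that $\dim\cG>\dim X_1$, and take a general point $z\in\cG^\circ$. The fibre of $\psi$ through $z$ has positive dimension and is quasi-finite over $B$. So some function on $B$ vanishes at $\pi(z)$ but on no component of this fibre through $z$. Replace $B$ by a component through $\pi(z)$ of the zero set of this function. Both $\dim\cG$ and the fibre dimension of $\psi$ at $z$ drop by one, so $\psi$ remains dominant. Repeating this, we make $\psi$ generically finite.

The components of the geometric generic fibre of $\X/S$ are conjugate over $k_0(S)$. By (a) we can therefore embed $k_1$ in $\overline{k(t)}$ so that $X_1$ becomes a component of the geometric generic fibre of $V/T$. Extend scalars along this embedding, and descend $\cG$, $B$ and $\psi$ to a finite extension of $k(t)$.

Taking function fields, we obtain a finite extension $L$ of $k(V)$ and a subfield $k(t)\subset K\subset L$. The field $L$ is the function field of a geometrically normal, geometrically integral projective $K$-variety $G$ of dimension $\kappa$, and $h^\kappa(\O_G)=h^0(K_Y)$.

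\medskip
\emph{Step 4.} We now obtain the genus bound by estimating $\rho_K(M)$ from both sides, where $M=M(V^\circ)_L$.

A divisorial valuation of $L$ that is trivial on $K$ has a centre on $V^\circ$, because $V^\circ$ is proper over $T^\circ$. Since $V^\circ$ is smooth, parts (2) and (3) of Lemma \ref{res} show that $M$ has no residue along such a valuation.

Spread $G$ out to a normal variety that is projective over a $k$-model of $K$. The finite group $M$ has non-zero residues along only finitely many of its prime divisors, and none of these dominates the base. After shrinking the base, Lemma \ref{res}(1) shows that $M$ is defined on the whole total space. Taking for $\cQ$ the entire top direct image and using (\ref{AS}), we get
$$\rho_K(M)\le\length H^\kappa(G_{\bar K},\Lambda)\le s\cdot h^0(K_Y).$$

On the other hand, let $w$ be a valuation of $L$ above the divisor $U\subset V$. It is non-trivial on $K$, since $t\in K$. By (c) we have $\res_wM=e(w)M(U)_{k(w)}$. Lemmas \ref{size}(2) and \ref{estimate} give
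$$\rho_K(M)\ge\binom{m+\kappa}{\kappa}s-C,$$
with $C$ independent of $s$. Letting $s$ tend to infinity proves the first assertion.

\medskip
\emph{Step 5.} It remains to show that $K_Y$ is big when $m\ge1$.

Choose $j$ such that the map defined by $|jK_Y|$ has an image of maximal dimension. Let $\tilde Y$ be the normalization of its graph, and let $\pi:\tilde Y\to B$ be the Stein factorization. The field $K=\Omega(B)$ contains every ratio of two sections of a multiple of $K_Y$.

Suppose that the generic fibre $\tilde Y_K$ has dimension $\kappa'\ge 1$. Let $G$ be the normalization of the reduced geometric generic fibre. Its generic point maps to the generic point of $Y$, so $G$ sweeps out $\X$. Step 4 gives $h^{\kappa'}(\O_G)\ge2$. The map $H^{\kappa'}(\tilde Y_{\bar K},\O)\to H^{\kappa'}(G,\O)$ is onto, since the cokernel of the map of structure sheaves is supported in smaller dimension.

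By duality, $K_{\tilde Y}$ has two sections on $\tilde Y_K$ whose ratio is not in $K$. For large $a$ they extend to sections of $K_{\tilde Y}+a\pi^*A$, where $A$ is the pull-back to $B$ of the hyperplane class. Pushing down to $Y$ gives two sections of $(1+aj)K_Y$ with the same ratio, a contradiction.
\end{proof}

The next lemma verifies condition (c) by means of differential forms. Only the degeneration is lifted to $W$; the variety $Y$ is not. Write $U=P\setminus D$, where $P$ is a product of projective spaces, and lift the hyperplanes to $W$. Let $T_s\subset\A^1_{W_s}$ be the open subscheme with underlying space $T$.

\begin{Lemma}\label{lift}
Let $V\to T$ satisfy {\rm (a)} and {\rm (b)}. Suppose that for every $s$ there are a separated flat local complete intersection morphism $\cV\to T_s$ of finite type and a universal homeomorphism $\cV\otimes k\to V$ over $T$, with the following properties.
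\begin{enumerate}
\item The fibre $\cU$ over $t=0$ is $U_{W_s}\times\Spec A$, compatibly with the map to $U$, where $A$ is a finite flat local $W_s$-algebra.
\item The image of $H^0(\cV,\omega_{\cV/T_s})\to H^0(\cU,\omega_{\cU/W_s})$ contains $H^0(P_{W_s},K_P+D)\otimes\omega_A$.
\end{enumerate}
Then {\rm (c)} holds.
\end{Lemma}

\begin{proof}
Put $n=\dim U$. Since $\Lambda$ is self-injective, we must show that $\partial:H^n_c(U)\to H^{n+1}_c(V^\circ)$ is injective.

We use coherent cohomology with proper support and its trace map \cite{De}. The inclusion $\Lambda\subset\O_\cU$ and the trace give a pairing
$$\langle\ ,\ \rangle:H^n_c(U)\times H^0(\cU,\omega_{\cU/W_s})\to W_s.$$
Let $\eta\in H^0(\cV,\omega_{\cV/T_s})$, and let $j$ be the inclusion of $V^\circ$. Multiplication by $\eta\wedge dt/t$ maps the sequence $0\to j_!\Lambda\to\Lambda\to\Lambda_U\to0$ to the residue sequence
$$0\to\omega_{\cV/W_s}\to\omega_{\cV/W_s}(\cU)\to\omega_{\cU/W_s}\to0.$$
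The boundary map of the latter sequence respects traces up to sign. Hence $\partial\xi=0$ implies $\langle\xi,\eta|_\cU\rangle=0$ for all $\eta$. By (2) and Serre duality, $\xi$ then maps to zero in $H^n(P_{W_s},\O(-D))\otimes A$.

So it suffices to prove that $H^n_c(U)\to H^n(P_{W_s},\O(-D))$ is injective on $p$-torsion. By Lemma \ref{arr}, the $p$-torsion of the source is $H^n_c(U,\FF_p)$. The target is free over $W_s$, and its $p$-torsion is $H^n(P,\O(-D))$. The map between these two groups is injective, by the Artin--Schreier sequence for the ideal $\O(-D)$ and the vanishing of $H^{n-1}(P,\O(-D))$.
\end{proof}

\section{Ein's theorem for complete intersections}

\begin{Theorem}\label{ein}
Let $X\subset\PP^n$ be a very general complete intersection of type $(d_1,\dots,d_c)$, and put $d=\sum d_i$. Let $Y\subset X$ be a subvariety of dimension $\kappa\ge1$ and codimension $e$. If
$$m=d-n-1-e\ge 0$$
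then $p_g(Y)\ge\binom{m+\kappa}{\kappa}$. If $m\ge1$ then $Y$ is of general type.
\end{Theorem}

\begin{proof}
Let $S_r$ be the affine space over $k_0$ of tuples $F$ of forms of degrees $d_1,\dots,d_c$ on $\PP^r$. Let $\X_r=\{(F,x):F(x)=0\}\subset S_r\times\PP^r$.

\medskip
\emph{Step 1.} We first construct a degeneration of level $m$ of $\X_r/S_r$, whenever $r>c$ and $d=r+1+m$ with $m\ge0$.

Take $d$ linear forms $\lambda_{ij}$ in general position and a tuple $F'$ whose coefficients are algebraically independent over theirs. Consider the family
$$\lambda_{i1}\cdots\lambda_{id_i}+tF'_i=0\qquad(i=1,\dots,c).$$
Choose $T$ so that the family is smooth over $T^\circ$. From the fibre over $0$ keep only the open subset $U$ on which $\lambda_{11}=\dots=\lambda_{c1}=0$ and no other $\lambda_{ij}$ vanishes. This is the complement of $d-c=(r-c)+1+m$ hyperplanes in $P=\PP^{r-c}$. So (a) and (b) hold.

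Now lift all coefficients to $W$. The relative dualizing sheaf is $\O(m)$, and it restricts to $K_P+D$ on $P$. Forms of degree $m$ on $\PP^r$ restrict onto those on $P$. Thus Lemma \ref{lift} applies with $A=W_s$.

\medskip
\emph{Step 2.} Following Riedl and Yang, we enlarge $\PP^n$ until $Y$ moves in a covering family.

Let $F$ be the equations of $X$. Extend $F$ successively to tuples $F^{(r)}$ on $\PP^r\supset\PP^n$, adjoining all the new coefficients to the ground field as independent variables. This does not affect the assertions about $Y$. The generic point $y$ of $Y$ gives a point $(F^{(r)},y)$ of $\X_r$. Let $\Y_r\subset\X_r$ be the smallest closed $\GL_{r+1}$-invariant subset containing it. This set is irreducible, and we denote its codimension by $\eps_r$.

Since $X$ is very general, $\eps_n\le e$. If $\eps_r=0$ then $Y$, translated by a generic element of $\GL_{r+1}$ over a larger field, sweeps out $\X_r$.

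Let $o=(1:0:\dots:0)$, and let $A_r$ and $B_r$ be the fibres of $\X_r$ and $\Y_r$ over $o$. Then $B_r$ is irreducible of codimension $\eps_r$ in the vector space $A_r$, and it is invariant under the stabilizer of $o$. Let $\fm$ be the $r$-dimensional space of linear forms vanishing at $o$. For $F\in B_r$ and a tuple $P$ of forms of degrees $d_i-1$, put
$$\Sigma(F,P)=\{\lambda\in\fm: F+\lambda P\in B_r\}.$$

\begin{Lemma}\label{drop}
Every component of $\Sigma(F,P)$ has dimension at least $r-(\eps_r-\eps_{r+1})$. If $\eps_r>0$ then $\eps_{r+1}<\eps_r$, and if $\eps_r=0$ then $\eps_{r+1}=0$.
\end{Lemma}

\begin{proof}
Consider the pairs consisting of $\tilde F\in A_{r+1}$ and a hyperplane $H\ni o$ such that $\tilde F|_H\in B_r$. They form an irreducible variety of dimension $\dim A_{r+1}+r-\eps_r$. By the construction of $F^{(r+1)}$, its image in $A_{r+1}$ is $B_{r+1}$. The set $\Sigma(F,P)$ is the open part of the fibre over $F+x_{r+1}P$ that consists of the hyperplanes $x_{r+1}=\lambda$. This gives the first claim, and also $\eps_{r+1}\le\eps_r$.

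If $\eps_{r+1}=\eps_r$ then $B_r$ is stable under adding any $\lambda P$. These elements span $A_r$, so $B_r=A_r$.
\end{proof}

By the lemma $\eps_{n+e}=0$. The theorem now follows from Step 1 and Theorem \ref{cover}.
\end{proof}

\section{Hypersurfaces and the locus of lines}

\begin{Theorem}\label{lines}
Let $X\subset\PP^n$ be a very general hypersurface of degree $d$. Let $Y\subset X$ be a positive-dimensional subvariety of codimension $e$ that is not contained in the union of the lines of $X$. Let $m\in\{0,1\}$ and assume that
$$e\le 2(d-n-1-m).$$
Then $p_g(Y)\ge1$, and if $m=1$ then $Y$ is of general type.
\end{Theorem}

\begin{proof}
We keep the notation of the proof of Theorem \ref{ein}, and we put
$$N=d-2-m.$$
If $\eps_{N+1}=0$ then $Y$ sweeps out $\X_{N+1}$, and we conclude as before. So assume that $\eps_{N+1}\ge1$. Lemma \ref{drop} then gives
\begin{equation}\label{lower}
\eps_r\ge N+2-r\qquad(n\le r\le N+1).
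\end{equation}
In particular $N+1-n<e\le2(N+1-n)$. It follows that $N\ge n$, $e\ge2$, $n\ge4$ and $d\ge6+m$.

If $\eps_r-\eps_{r+1}\ge2$ for all $n\le r\le N$, then $e\ge2(N+1-n)+1$, contrary to the hypothesis. So we can fix $r\le N$ with
$$\eps_r-\eps_{r+1}=1,\qquad\eps_r\ge2.$$

\medskip
\emph{Step 1.} We show that $B=B_r$ is cut out by a condition on a line. The line is found from the tangent space, as in \cite{Vo}, and the conclusion corresponds to the classification of $1$-clustered families in \cite{CoR}. For a line $\ell$, let $I(\ell)$ be the space of forms of degree $d$ vanishing on $\ell$.

\begin{Lemma}\label{line}
For every smooth point $F$ of $B$ there is a unique line $\ell_F\ni o$ with $I(\ell_F)\subset T_FB$. Moreover, $F+I(\ell_F)\subset B$.
\end{Lemma}

\begin{proof}
Let $\mu_P:\fm\to A_r/T_FB$ be multiplication by $P$. Its kernel is the tangent space at $0$ to the scheme $\Sigma(F,P)$, so $\mu_P$ has rank at most $1$ by Lemma \ref{drop}. In a linear space of maps of rank at most $1$, the non-zero maps all have the same image or all have the same kernel. The images of the $\mu_P$ span a space of dimension $\eps_r\ge2$. So the non-zero $\mu_P$ have a common kernel $\fm_F$. This is a hyperplane in $\fm$, and it defines the line $\ell_F$.

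Choose $P_1,P_2$ such that $\mu_{P_1}$ and $\mu_{P_2}$ have distinct non-zero images. The scheme $\Sigma(F,P_i)$ is smooth of dimension $r-1$ at $0$. Let $\Sigma_i$ be its component through $0$. The scheme
$$\Sigma=\{(\lambda_1,\lambda_2):F+\lambda_1P_1+\lambda_2P_2\in B\}$$
has tangent space $\fm_F\times\fm_F$ at $0$.

By Lemma \ref{drop}, the fibre of $\Sigma$ over the generic point of $\Sigma_1$ has dimension at least $r-1$ at $\lambda_2=0$. So $\Sigma$ is smooth of dimension $2r-2$ at $0$, and its component through $0$ lies in $\Sigma_1\times\fm$. By symmetry this component is $\Sigma_1\times\Sigma_2$.

The same argument applies to the pair $(P_1,P_2-aP_1)$ for every scalar $a$. Since
$$\lambda_1P_1+\lambda_2P_2=(\lambda_1+a\lambda_2)P_1+\lambda_2(P_2-aP_1),$$
we get $\Sigma_1+a\Sigma_2\subset\Sigma_1$. So $\Sigma_1$ contains the linear span of $\Sigma_2$, and comparing dimensions gives $\Sigma_1=\Sigma_2=\fm_F$. As $B$ is closed, $F+\fm_FP_1+\fm_FP_2\subset B$ for all $P_1,P_2$.

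It follows that if $\lambda\in\fm_F$ and $F'=F+\lambda P$ is a smooth point of $B$, then $\ell_{F'}=\ell_F$. Iterating $r-1$ times shows that a general element of $F+I(\ell_F)$ lies in $B$.
\end{proof}

Let $F\in B$ be general. Let $\nu$ be the number of distinct zeros of $F$ on $\ell=\ell_F$, with $\nu=0$ if $F|_\ell=0$. Choose coordinates with $\ell=\{x_2=\dots=x_r=0\}$. The space $A_r/I(\ell)$ has dimension $d$.

Its subspace $T_FB/I(\ell)$ contains the tangent space to the orbit of $F|_\ell$ under the stabilizer of $o$ in $\GL_2$. This orbit has dimension $\min(\nu,3)$. By invariance of $B$, the subspace also contains the $r-1$ vectors $x_1\,\partial F/\partial x_j$ with $j\ge2$. These vectors are general, because $F$ can be replaced by a general element of $F+I(\ell)$. Since $\eps_r>0$, we obtain
$$\eps_r\le d-\min(\nu,3)-(r-1).$$
Together with (\ref{lower}) this gives $\nu\le m+1$.

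Suppose that $\nu=0$. Then $F^{(r)}$ vanishes on a line through $y$. Vanishing on a given line through $y$ that is not in $\PP^n$ imposes $d$ independent conditions on the new coefficients of $F^{(r)}$. The lines through $y$ form a family of dimension $r-1<d$. So the line lies in $\PP^n$, and hence in $X$. This contradicts the hypothesis on $Y$. Therefore $1\le\nu\le m+1$.

\medskip
\emph{Step 2.} We introduce the family of lines of high contact and show that $Y$ sweeps it out.

Let $a_1,\dots,a_\nu$ be the multiplicities of the zeros of $F|_\ell$, where $a_1$ is the multiplicity at $o$. Write $a_i=q_ib_i$, with $q_i$ a power of $p$ and $b_i$ prime to $p$. Let $Z$ be the variety of tuples $(\ell,[\zeta_1],\dots,[\zeta_\nu])$, where $\ell\subset\PP^N$ is a line and $\zeta_i$ is a non-zero element of the two-dimensional space of $q_i$-th powers of linear forms on $\ell$. It is a fibre product of $\nu$ $\PP^1$-bundles over the Grassmannian. Put $\varphi=\prod\zeta_i^{b_i}$ and
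$$\cD=\{(F,z)\in S_N\times Z: F|_\ell\text{ is a scalar multiple of }\varphi\}.$$
This is a vector bundle over $Z$, of codimension $d$ in $S_N\times Z$. We use the forms $\zeta_i$ instead of the points of contact because this makes $\cD\to S_N$ generically smooth.

Let $\cD_r$ be the analogous variety for $\PP^r$. The assignment $F\mapsto\ell_F$ is an equivariant morphism on the smooth locus of $B$. The marked point determines $[\zeta_1]$. If $\nu=2$, then $F|_\ell$ determines $[\zeta_2]$ rationally, since $p\nmid b_2$. So we get an equivariant morphism from a dense invariant open subset of $\Y_r$ to $\cD_r$. It is injective on points.

This morphism is dominant. Indeed, $\GL_{r+1}$ is transitive on lines with $\nu$ distinct marked points, and by Lemma \ref{line} the image is dense in the fibre over such a configuration. Now pass from $F^{(r)}$ to $F^{(N)}$ and translate by a generic element of $\GL_{N+1}$. We find that $Y$ sweeps out $\cD$. By Theorem \ref{cover}, it remains to construct a degeneration of level $m$ of $\cD/S_N$.

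\medskip
\emph{Step 3.} We check that the fibre $\cD_F$ over a general $F$ is smooth of dimension $2N-2+\nu-d$.

We may assume that $F$ defines a smooth hypersurface. At a point of $\cD_F$ choose coordinates $(u:v:z_1:\dots:z_{N-1})$ with $\ell=\{z=0\}$, and write
$$F=\gamma\varphi+\sum z_jG_j(u,v)\pmod{(z)^2}.$$
Put $\varphi^{(i)}=\varphi\,\zeta_i'/\zeta_i$, where $\zeta'_i$ is a $q_i$-th power of a linear form and is independent of $\zeta_i$. If $\cD_F$ is not smooth of the expected dimension at this point, then a non-zero functional $\theta$ on binary forms of degree $d$ kills $\varphi$, all $\gamma\varphi^{(i)}$, and all $uG_j$ and $vG_j$.

The functional $\theta$ cannot be evaluation at a point of $\ell$. Such a point would be a zero of $\varphi$ and of all $G_j$. If $\gamma\ne0$, it would be a multiple zero of $\varphi$, because the $\varphi^{(i)}$ vanish there. Either way it would be a singular point of the hypersurface. So the functionals $\theta(u\,\cdot)$ and $\theta(v\,\cdot)$ are independent, and $\theta$ imposes $2(N-1)$ conditions on the $G_j$.

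For $\gamma=0$, the pairs $(\ell,[\theta])$ form a family of dimension $2N-2+d$, and each imposes $2N-1+d$ conditions on $F$. Now let $\gamma\ne0$. The forms $\varphi,\varphi^{(1)},\dots,\varphi^{(\nu)}$ are independent, except possibly on the divisor where $\zeta_1$ and $\zeta_2$ have the same zero. On that divisor they span a space of dimension at least $2$. So the pairs $(z,[\theta])$ form a family of dimension at most $2N-3+d$, and each imposes $2N-2+d$ conditions. In both cases no such pair exists for general $F$.

\medskip
\emph{Step 4.} Now we write down the degeneration. The idea is to let the hypersurface approach a fixed line in such a way that the equations for nearby lines split into two independent systems.

Put $a=a_1$. We work in the chart of lines $z=xv+yu$ with $x,y\in\A^{N-1}$, and we write
$$F|_\ell=\sum_{i=0}^d F_i(x,y)\,u^iv^{d-i}.$$
Let $0\le i<j\le d$, and let $g$ be a polynomial of degree $j-i$ on $\A^{N-1}$. The form $u^iv^{d-i}g(z/v)$ contributes only to $F_i,\dots,F_j$, and its contribution to $F_i$ is $g(x)$. We call it an \emph{$x$-block at $i$}. Symmetrically, $u^jv^{d-j}g(z/u)$ contributes only to $F_i,\dots,F_j$, and its contribution to $F_j$ is $g(y)$. We call it a \emph{$y$-block at $j$}.

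Let $i_1<\dots<i_{d-\nu}$ be the elements of $\{1,\dots,d-1\}\setminus\{a\}$. Choose $\mu$ and $\mu'$ with
$$\mu+\mu'=d-\nu,\qquad 2\le\mu,\mu'\le N-1,\qquad i_{\mu+1}=i_\mu+1.$$
For $\nu=1$ we can take $\mu=3$, since $d\ge6+m$. For $\nu=2$ we have $m=1$ and $d\ge7$, and one of $\mu=2,3$ works.

Define heights by $h(i_1)=h(i_{d-\nu})=d$, by $h(i_l)=\mu+1-l$ for $1<l\le\mu$, and by $h(i_l)=l-\mu$ for $\mu<l<d-\nu$. Fix an integer $R>d$. Put $h(a)=0$ and $h(0)=Ra$, and if $\nu=2$ put $h(d)=R(d-a)$. Let $F_t$ be the sum of the following terms:
\begin{itemize}
\item $u^av^{d-a}+t^{h(0)}v^d$, together with $t^{h(d)}u^d$ if $\nu=2$;
\item $t^d$ times an $x$-block at $i_1$ of degree $d-2-\mu$, and $t^d$ times a $y$-block at $i_{d-\nu}$ of degree $d-2-\mu'$;
\item $t^{h(i_l)}$ times an $x$-block at $i_l$ of degree $1$, for $1<l<\mu$;
\item $t^{h(i_l)}$ times a $y$-block at $i_l$ of degree $1$, for $\mu+1<l<d-\nu$;
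\item $t\,u^{i_\mu}v^{d-1-i_\mu}\lambda(z)$ with $\lambda$ a general linear form, which is at once an $x$-block at $i_\mu$ and a $y$-block at $i_{\mu+1}$;
\item $t^{Rd+1}F'$, where the coefficients of $F'$ are algebraically independent over all the other coefficients.
\end{itemize}
In the second, third and fourth items, each polynomial $g$ is a product of general affine linear functions. The last term makes $F_t$ generic in $S_N$. By Step 3 we can choose $T$ so that $\cD_{F_t}$ is smooth for $t\in T^\circ$.

Substitute
$$\varphi=(u+t^R\sigma v)^a(v+t^R\tau u)^{d-a}=\sum\varphi_i\,u^iv^{d-i},$$
omitting $\tau$ if $\nu=1$. For $t\ne0$, the functions $x$, $y$, $\sigma'=\sigma^{q_1}$ and $\tau'=\tau^{q_2}$ are coordinates on an open cell of $Z$. The coefficient $\varphi_i$ is divisible by $t^{R|i-a|}$. Over this cell, $\cD_{F_t}$ is given by the equations
\begin{equation}\label{chart}
t^{-h(i)}\bigl((F_t)_i(x,y)-\gamma\varphi_i\bigr)=0\qquad(i=0,\dots,d),
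\end{equation}
where $\gamma$ is an additional variable.

These equations are regular at $t=0$. Indeed, the two large blocks have degrees at most $\mu'$ and $\mu$, both less than $d-\nu-1$, so neither reaches the index of the other. Each remaining block, apart from the shared one, reaches only one further index, and that index has smaller height. At $t=0$ the equations become
$$\gamma=1,\qquad \sigma'^{\,b_1}=\tau'^{\,b_2}=1,\qquad g_{i_l}(x)=0\ \ (l\le\mu),\qquad g_{i_l}(y)=0\ \ (l>\mu),$$
where $g_i$ is the polynomial of the block at $i$.

Let $U$ be the open subset of this fibre on which $\sigma'=\tau'=1$ and exactly the first linear factor of each $g_i$ vanishes. It is a product of two varieties. The first is an affine space of dimension $n_1=N-1-\mu$ with $d-3-\mu=n_1+m$ general hyperplanes removed. Counting the hyperplane at infinity, this is an arrangement variety of level $m$. The same holds for the second factor.

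The scheme (\ref{chart}) is smooth over $T$ along $U$. Remove the rest of its fibre over $0$, and glue it over $T^\circ$ to the family $\cD_{F_t}$. The connected component containing $U$ is a variety $V\to T$ satisfying (a) and (b).

\medskip
\emph{Step 5.} Finally, we verify (c) by means of Lemma \ref{lift}.

The definition of $Z$ uses the Frobenius map, so we lift a homeomorphic model. Let $\tilde Z$ be the $W$-scheme of lines in $\PP^N$ with $\nu$ marked points. Let $L$ be the Pl\"ucker class, and let $H_i$ be the hyperplane class at the $i$-th point. The binary forms with zeros of orders $a_i$ at the marked points make up a line subbundle $\Phi$ of the bundle of binary forms of degree $d$. Its class is $dL-\sum a_iH_i$. Let $E$ be the quotient bundle.

Lift $F_t$ to $W[t]$ term by term, keeping each $g_i$ a product of affine linear functions. Over $T^\circ$, let $\cV$ be the zero scheme modulo $p^s$ of the resulting section of $E$. Near $U$, define $\cV$ by the equations (\ref{chart}) in the variables $x,y,\sigma,\tau,\gamma$.

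The map $\tilde Z\otimes k\to Z$ is a universal homeomorphism, and it induces one from $\cV\otimes k$ to $V$, once we keep the corresponding open part. All fibres have the expected dimension, so $\cV\to T_s$ is a flat local complete intersection morphism. Its fibre over $0$ is $U_{W_s}\times\Spec A$, where $A$ is the local factor at $\sigma=\tau=1$ of
$$W_s[\sigma,\tau]/(\sigma^a-1,\ \tau^{d-a}-1).$$
As before, $\tau$ is omitted if $\nu=1$.

Over $T^\circ$ the dualizing sheaf is the restriction of $K_{\tilde Z}+\det E$, and $\gamma$ is the local expression of a global section of $\Phi$ on $\cV$. We have
$$K_{\tilde Z}+\det E-\Phi=\sum_i(2a_i-2)H_i+\Bigl(\frac{d(d+1)}2-2d-N-1+\nu\Bigr)L.$$
The coefficient of $L$ is at least $2$, since $N\le d-2$ and $d\ge6$. On our cell, the sections of $L$ include $1$ and the coordinates of $x$ and $y$. The sections of $H_1$ include $1$ and $t^R\sigma$, and those of $H_2$ include $1$ and $t^R\tau$.

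Let $\eta_0$ be the generator of the dualizing sheaf given by the Poincar\'e residue for the equations (\ref{chart}). Up to a constant unit and a power of $t$, it agrees with the trivialization coming from the cell. Hence the forms
$$\gamma\,\sigma^i\tau^j\,P(x)\,Q(y)\,\eta_0\qquad(0\le i<a_1,\ \ 0\le j<a_2,\ \ \deg P\le m,\ \ \deg Q\le m)$$
are global sections of $\omega_{\cV/T_s}$.

At $t=0$ we have $\gamma=1$, and the monomials $\sigma^i\tau^j$ span $A$. The form $\eta_0$ becomes the product of a generator of $\omega_A$ and two further factors. Each of these is the volume form of one of the two affine spaces, divided by the equations of the hyperplanes removed from it. Multiplying by $P(x)Q(y)$ therefore gives all the logarithmic top forms on $U$. So Lemma \ref{lift} applies, and the proof is complete.
\end{proof}

An incidence count shows that the lines on a general hypersurface of degree $d$ in $\PP^n$ cover a set of dimension at most $2n-2-d$, and that there are no lines if $d\ge2n-2$. This gives Voisin's theorem in characteristic $p$.

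\begin{Corollary}\label{voisin}
Let $X\subset\PP^n$ be a very general hypersurface of degree $d$, and let $Y\subset X$ be a subvariety of dimension $\kappa$ with $1\le\kappa\le n-3$. If $d\ge2n-1-\kappa$ then $p_g(Y)\ge1$. If $d\ge2n-\kappa$ then $Y$ is of general type.
\end{Corollary}

\begin{proof}
Take $m=0$ in the first case and $m=1$ in the second. The union of the lines has dimension less than $\kappa$, and
$$2(d-n-1-m)\ge2(n-2-\kappa)\ge n-1-\kappa=e.\qedhere$$
\end{proof}

Theorem \ref{main} follows in the same way. Every positive-dimensional subvariety has $e\le n-2$, and the inequality $n-2\le2(d-n-2)$ is equivalent to $d\ge\frac{3n+2}{2}$. This gives (1). If $n\ge6$ and $d\ge2n-2$, then $d\ge\frac{3n+2}2$ and $X$ contains no lines. This gives (2).

\begin{Example}
Every hypersurface of degree $d\le2n-3$ in $\PP^n$ contains a line. So for $n\ge6$, in every positive characteristic, all positive-dimensional subvarieties of a very general hypersurface are of general type if and only if $d\ge2n-2$.
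\end{Example}

The method bounds the geometric genus of a subvariety, but it does not relate the canonical class to the degree. In particular, it does not give Clemens' linear lower bound for the genus of a curve in terms of its degree.

\begin{thebibliography}{SGA}

\bibitem[BP]{BP} F. Bastianelli, G. Pacienza, Subvarieties of complete intersections of large degree, arXiv:2602.13083.

\bibitem[Cl]{Cl} H. Clemens, Curves on generic hypersurfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{19} (1986), 629--636.

\bibitem[ClR]{ClR} H. Clemens, Z. Ran, Twisted genus bounds for subvarieties of generic hypersurfaces, \emph{Amer. J. Math.} \textbf{126} (2004), 89--120.

\bibitem[CoR]{CoR} I. Coskun, E. Riedl, Clustered families and applications to Lang-type conjectures, arXiv:2010.11301.

\bibitem[De]{De} P. Deligne, Cohomologie \`a support propre et construction du foncteur $f^!$, appendix to R. Hartshorne, \emph{Residues and duality}, Lecture Notes in Math. \textbf{20}, Springer, 1966.

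\bibitem[Ei]{Ei} L. Ein, Subvarieties of generic complete intersections, \emph{Invent. Math.} \textbf{94} (1988), 163--169; II, \emph{Math. Ann.} \textbf{289} (1991), 465--471.

\bibitem[Es]{Es} H. Esnault, Varieties over a finite field with trivial Chow group of $0$-cycles have a rational point, \emph{Invent. Math.} \textbf{151} (2003), 187--191.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge University Press, 1998.

\bibitem[Pa]{Pa} G. Pacienza, Subvarieties of general type on a general projective hypersurface, \emph{Trans. Amer. Math. Soc.} \textbf{356} (2004), 2649--2661.

\bibitem[Pt]{Pt} Zs. Patakfalvi, Pseudo-effectivity of the relative canonical divisor and uniruledness in positive characteristic, arXiv:2009.07158.

\bibitem[RW]{RW} E. Riedl, M. Woolf, Rational curves on complete intersections in positive characteristic, arXiv:1609.05958.

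\bibitem[RY]{RY} E. Riedl, D. Yang, Rational curves on general type hypersurfaces, arXiv:1605.01759; Applications of a grassmannian technique in hypersurfaces, arXiv:1806.02364.

\bibitem[SGA]{SGA} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4)}, Lecture Notes in Math. \textbf{269}, \textbf{270}, \textbf{305}, Springer, 1972--1973.

\bibitem[Sh]{Sh} T. Shioda, An example of unirational surfaces in characteristic $p$, \emph{Math. Ann.} \textbf{211} (1974), 233--236.

\bibitem[Sm]{Sm} G. Smith, Covering gonalities of complete intersections in positive characteristic, arXiv:2005.08878.

\bibitem[Vo]{Vo} C. Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, \emph{J. Differential Geom.} \textbf{44} (1996), 200--213; correction, \textbf{49} (1998), 601--611.

\end{thebibliography}

\end{document}
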